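\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\LL}{\mathbb{L}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title{Arcs, discriminants and resolution of singularities}
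\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary variety $X$ in a smooth affine ambient space $Y$ of
characteristic zero, we write down an ideal that agrees with the ideal
of $X$ off the singular locus, and we compute the valuation $d_X$ on
$\cL(Y)$ from any log resolution of this ideal. We also obtain
resolution formulae for the geometric and the arithmetic Poincar\'e
series, in every dimension. If $\dim X\geq 1$, their poles have order at
most $\dim X$, and this bound is optimal. Finally, we give a necessary
and sufficient condition for the two series to coincide.
\end{abstract}
\maketitle

\section{Introduction}
Let $X\subsetneq\A^d_k$ be a non-empty closed subvariety of dimension
$m$ over a field $k$ of characteristic zero. Varieties are reduced, but
they may be reducible. An arc on $X$ is a power series solution of the
equations of $X$, and an $n$-jet is a solution modulo $t^{n+1}$. On a
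singular variety, a jet need not be the truncation of an arc. For an arc
$\psi$ in the ambient space, this failure is measured by
$$d_X(\psi)=\sup\{\ord_t(\psi-\varphi)\mid \varphi\ \text{an arc on}\ X\},$$
where coefficients are taken in an algebraically closed field.

Denef and Loeser attached two generating series to the liftable jets.
The geometric Poincar\'e series $P_{geom}$ records their classes in the
Grothendieck ring of varieties \cite{DL99}. The arithmetic series
$P_{arith}$ also remembers over which fields a lifting exists, and it
specializes to the $p$-adic series of Serre and Oesterl\'e \cite{DL01}.
Both were shown to be rational by quantifier elimination.

Nicaise \cite{Nic} computed $d_X$ and $P_{geom}$ when $X$ has an
embedded resolution by a special sequence of point blow-ups. He proved
that $P_{arith}=P_{geom}$ in this case, under some conditions on rational
points. The series are also known for plane branches \cite{DL01}, for
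toric varieties \cite{LR,CG1,CG3}, and for quasi-ordinary hypersurfaces
\cite{Rond,CG2}. Cobo Pablos and Gonz\'alez P\'erez \cite{CG1} point out
that there is no general formula in terms of a resolution, and they ask
for a description by logarithmic Jacobian ideals. For general $X$, the
theorem of Pas \cite{Pas} shows that liftability is governed by the
leading terms of some finite list of functions. Denef \cite{Den16}
reproved this by toroidalization. Another general approach, based on
non-archimedean stratifications, is discussed in \cite{BH}.

In this paper we remove all hypotheses on $X$ from the main theorem of
\cite{Nic}. We construct an explicit ideal, equal to the ideal of $X$
outside $\Sing X$, with the following property. On any log resolution of
this ideal, $d_X(\psi)$ depends only on the stratum through which the
lifted arc passes and on its orders of contact, and it is the optimum of
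an integer program given by multiplicities (Theorem \ref{main}). In
particular, every $X$ has an embedded resolution on which a formula of
Nicaise's shape $d_X(\psi)=d_{X'}(\psi')+\lambda$ holds.

We then express $P_{geom}$ and $P_{arith}$ as sums over the strata of a
resolution (Theorems \ref{geom} and \ref{arith}). As for Igusa's zeta
function, each divisor contributes one factor to the denominator. The
poles are described by logarithmic Jacobians, and the optimal bound for
their order is $m$ when $m\geq1$ (Theorem \ref{poles}). Nicaise's
sufficient condition for $P_{arith}=P_{geom}$ is replaced by a necessary
and sufficient one (Theorem \ref{equal}). Our ideal has large degree,
and we do not determine which candidate poles are actual poles.

Section 2 fixes notation. Section 3 introduces the discriminant ideal and
proves the deformation result on which the paper rests. The formula for
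$d_X$ is established in Section 4. Sections 5 and 6 treat the geometric
series and its poles. The examples in Section 7 show, among other
things, that the numerical data of an arbitrary embedded resolution do
not suffice. Section 8 is devoted to the arithmetic series.

\section{Arcs and normal crossings divisors}
The letter $F$ always denotes a field containing $k$, and an $F$-arc is
an $F[[t]]$-point. We write $\cL$ and $\cL_n$ for arc and jet spaces,
$\pi_n$ for truncation, $\LL$ for the class of the affine line, and
$\mathcal{M}_k$ for $K_0(Var_k)[\LL^{-1}]$. We fix finitely many
generators $f_i$ of the ideal $\cI\subset k[y_1,\dots,y_d]$ of $X$. We
also fix a closed subvariety $X_0\subset X$, with ideal $\cI_0$, and put
$$P_{geom}(T)=\sum_{n\geq0}[\pi_n(\cL(X)_{X_0})]\,T^n,$$
where $\cL(X)_{X_0}$ consists of the arcs with origin in $X_0$. This
covers the global and the local series. By Greenberg's theorem \cite{Gr},
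$\pi_n(\cL(X)_{X_0})$ is constructible, and its points over an
algebraically closed field $F$ are truncations of $F$-arcs.

A \emph{log resolution} of an ideal is a proper birational morphism from
a smooth variety, which is an isomorphism outside the zero set of the
ideal, and after which the ideal is invertible and its zero set is a
strict normal crossings divisor. If a product of ideals becomes
invertible, so does each factor.

Let $D=\bigcup D_i$ be a strict normal crossings divisor on a smooth
variety $W$. A \emph{stratum} is a connected component $S$ of some
$\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$, and we write
$I=I(S)$. An arc $\gamma$ not contained in $D$ has \emph{type} $(S,c)$,
with $c\in\Z_{>0}^{I(S)}$, if $\gamma(0)\in S$ and $\gamma$ has order of
contact $c_i$ with $D_i$. Let $V_S\to S$ be the fibre product of the
normal bundles of the $D_i$, $i\in I(S)$, with their zero sections
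removed. The leading coefficients of the local equations of the $D_i$
along an $F$-arc $\gamma$ define its \emph{angular component}
$\ac(\gamma)\in V_S(F)$. For large $l$, the $l$-jets of type $(S,c)$ form
a Zariski locally trivial fibration over $V_S$, whose fibre is an affine
space of dimension $l\dim W-\sum c_i$. In particular they form a smooth
irreducible variety, and each point of $V_S(F)$ is the angular component
of an $F$-arc of type $(S,c)$.

Let $(W',D')$ be another such pair, and let $W'\to W$ be a morphism for
which the preimage of $D$ lies in $D'$. Let $a_{ij}$ be the multiplicity
of the pull-back of $D_i$ along $D'_j$. We say that a type $(S',c')$
\emph{lies over} $(S,c)$ if $S'$ is mapped into $S$ and
\begin{equation}\label{over}
\sum_{j\in I(S')}a_{ij}c'_j=c_i\qquad\text{for all }i\in I(S).
\end{equation}
This means that arcs of type $(S',c')$ are mapped to arcs of type $(S,c)$.
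Their angular components are transformed by a morphism $V_{S'}\to V_S$
that does not depend on $c'$.

Finally, let $\tilde X$ be the disjoint union of resolutions of the
irreducible components of $X$, $\Sing X$, $\Sing(\Sing X)$, and so on,
each an isomorphism over the smooth locus. By the valuative criterion,
every $F$-arc on $X$ lifts to an $F$-arc on $\tilde X$. We denote by
$x_1,\dots,x_d$ the coordinates of the map $\tilde X\to\A^d_k$.

\section{The discriminant ideal}
As in \cite{Den84}, we introduce a variable $r$ for the precision of an
approximation. For $0\le j\le d$, put
$O_j=k[y_1,\dots,y_d,r,v_1,\dots,v_j]$. A homomorphism of $k$-algebras
$O_j\to R$ is \emph{solvable} if it extends to a homomorphism $O_d\to R$
that kills all $f_i(y+rv)$. Thus an $F$-arc $(\psi,r)$ on $\A^{d+1}_k$ is
solvable if and only if $\psi$ is congruent modulo $r$ to an $F$-arc on
$X$.

We define finite sets $\cP_j\subset O_j$ by a version of the projection
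operator of Collins \cite{Col}. The set $\cP_d$ consists of the
$f_i(y+rv)$, together with $v_d$ and $v_d-1$. A \emph{truncation} of
$P=\sum_l P_lv_j^l\in\cP_j$ is a polynomial $\sum_{l\le l_0}P_lv_j^l$ with
$l_0\geq1$ and $P_{l_0}\ne0$. The set $\cP_{j-1}$ consists of
\begin{itemize}
\item the non-zero coefficients $P_l$ of all $P\in\cP_j$;
\item the non-zero coefficients, with respect to a new variable $\theta$,
of the resultants $\mathrm{Res}_{v_j}(P'(v_j),Q'(v_j+\theta))$, where
$P'$ and $Q'$ are truncations of elements of $\cP_j$, possibly equal;
\item $v_{j-1}$ and $v_{j-1}-1$, if $j>1$.
\end{itemize}
We put $n_j=(\sum_{P\in\cP_j}\deg_{v_j}P)!$, $e_j=n_{j+1}\cdots n_d$, and
$e=e_0$.

Let $\Delta=\sum_l\Delta_l(y)r^l$ be the product of the elements of
$\cP_0$, and let $M$ be its total degree. The \emph{discriminant ideal}
$\fd\subset O_0$ is generated by the polynomials $\Delta(y+ru,ar)$, with
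$u\in k^d$ and $a\in k^\times$. By Taylor's formula,
$$\fd=\sum_{i=0}^M r^i\,\fd_iO_0,\qquad
\fd_i=(\partial^\kappa\Delta_l\mid l+|\kappa|=i)\subset k[y],
\qquad \fd_M=(1).$$
The substitutions $(y,r)\mapsto(y+ru,ar)$ preserve solvability. The group
$G=\mathbb{G}_a^d$ acts on $\A^{d+1}_k$ by $u\cdot(y,r)=(y+ru,r)$, and
$\fd$ is $G$-stable.

Let $A$ be a regular noetherian domain over $k$, and put $R_A=A[s][[t]]$.
This is a regular domain whose group of units is $A^\times+tR_A$. A
\emph{monomial} is a unit times $s^\alpha t^\beta$. Since $s$ and $t$ are
prime, a factor of a monomial is a monomial. A \emph{$j$-family} over $A$
is a homomorphism $\Gamma:O_j\to R_A$ that sends each element of $\cP_j$
to zero or to a monomial. For a homomorphism $p:A\to F$, we obtain
$\Gamma_p:O_j\to F[[t]]$ by applying $p$ and setting $s=1$.

An extension of domains $A\subset B$ is \emph{elementary} if it is a
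finite composition of finite \'etale extensions and of extensions of the
form $A'\subset A'[w,1/q]$, where $q\in A'[w]$ is monic with invertible
discriminant. Then $\Spec B\to\Spec A$ is smooth and surjective.

The next result is in the spirit of Jung's method and of Zariski
equisingularity; compare \cite{PP}. The use of the mean of a cluster of
roots is a standard device in the cell decomposition of valued fields.

\begin{proposition}\label{deform}
Let $\Gamma$ be a $j$-family over $A$, and suppose that $\Gamma_p$ is
solvable for some $p:A\to F$. Then there is an elementary extension
$A\subset B$ such that $p$ extends to a homomorphism $B\to F$, and such
that $\Gamma$, with $s$ replaced by $s^{e_j}$, is solvable over $R_B$.
\end{proposition}

Taking $A=F$, applying $B\to F$, and setting $s=0$, we get the following
consequence.
\begin{itemize}
\item[$(*)_j$] If a $j$-family over $F$ is solvable at $s=1$, it is
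solvable at $s=0$.
\end{itemize}

\begin{proof}
We use descending induction on $j$. For $j=d$, the image of $f_i(y+rv)$
vanishes after specialization. It is therefore not a monomial, so it is
zero, and we take $B=A$.

Assume the proposition, and hence $(*)_j$, for some $j\geq1$. Let $\Gamma$
be a $(j-1)$-family with $\Gamma_p$ solvable. Let $v^0\in F[[t]]$ be the
value of $v_j$ in a solution, and put $n=n_j$.

\emph{The roots.} Let $\Xi$ be the set of roots of the non-zero
polynomials $\Gamma(P)\in R_A[v_j]$, $P\in\cP_j$. It contains $0$ and $1$.
The leading coefficients of these polynomials are monomials, so the roots
are integral over $R_A[1/st]$. Each of the polynomials of positive degree
is the image of a truncation of the same degree. For two of them, the
lowest non-zero coefficient in $\theta$ of the resultant is a monomial. Up
to sign and powers of the leading coefficients, it is the product of the
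non-zero differences of their roots. Hence $\prod_{\xi\in\Xi}(v_j-\xi)$
has coefficients in $R_A[1/st]$ and invertible discriminant.

This polynomial defines a finite \'etale cover, whose ramification indices
along $st=0$ divide $n$. By Abhyankar's lemma \cite[XIII.5.2]{SGA}, its
pull-back extends to a finite \'etale cover of $A[s^{1/n}][[t^{1/n}]]$.
By completeness, such a cover comes from $A[s^{1/n}]$. It then comes from
$A$, since $A$ is normal and the affine line in characteristic zero is
geometrically simply connected. Replace $s$ by $s^n$ in $\Gamma$, which
does not change $\Gamma_p$. We obtain a connected finite \'etale Galois
extension $A_1$ of $A$, containing the group $\mu_n$ of $n$-th roots of
unity, such that
$$\Xi\subset R_1[1/st],\qquad R_1=A_1[s][[t^{1/n}]].$$
The difference of two distinct roots is invertible in $R_1[1/st]$. So it
is a unit of $R_1$ times $s^\alpha t^\beta$, with $\alpha\in\Z$ and
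$\beta\in\frac1n\Z$. In this proof we call such elements monomials too.

If $\xi,\eta,\eta'$ are distinct roots, and $\xi-\eta$ and $\xi-\eta'$
have exponents $(\alpha,\beta)$ and $(\alpha',\beta')$, then
\begin{equation}\label{compare}
\beta\le\beta'\ \Longrightarrow\ \alpha\le\alpha'.
\end{equation}
Indeed, if $\beta=\beta'$ and $\alpha\neq\alpha'$, then $\eta-\eta'$ is
not a monomial. If $\beta<\beta'$, then the monomial $\eta-\eta'$ has
exponents $(\alpha,\beta)$, so $\xi-\eta'\in s^\alpha t^\beta R_1$.
Apply (\ref{compare}) to triples containing $0$ and $1$. It shows that a
root $\xi$ with $\ord_t\xi\geq0$ lies in $R_1$, and that one of $\xi$ and
$\xi-1$ is then a unit.

\emph{The nearest cluster.} Extend $p$ to $\bar p:A_1\to F^{alg}$. We
denote by a bar the result of applying $\bar p$ and setting $s=1$. This
preserves the $t$-order of monomials. Put
$$\rho=\max_{\xi\in\Xi}\ord_t(v^0-\bar\xi)\in[0,\infty].$$
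Let $\Xi_0$ be the set of roots that attain the maximum, and let $\xi_*$
be their arithmetic mean. As $\rho\geq0$, we have $\Xi_0\subset R_1$.

The group $\mu_n$ acts on $R_1$ by $t^{1/n}\mapsto\zeta t^{1/n}$, and it
preserves $\Xi_0$ because $v^0\in F[[t]]$. The group $\Gal(A_1/A)$ acts on
coefficients. Let $H$ be the stabilizer of $\Xi_0$ in it, and put
$A_0=A_1^H$. Then $\xi_*\in R_{A_0}$. For $\sigma\in\Gal(F^{alg}/F)$ we
have $\sigma\bar p=\bar pg$ for some $g\in\Gal(A_1/A)$. Since $\sigma$
fixes $v^0$, this $g$ lies in $H$. Thus $\bar p(A_0)\subset F$.

\emph{The value of $v_j$.} We construct an elementary extension $A'$ of
$A_0$, an extension $p':A'\to F$ of $\bar p|_{A_0}$, and an element
$v\in R_{A'}$, with two properties. First, each $v-\xi$, $\xi\in\Xi$, is
zero or a monomial over $A'\otimes_{A_0}A_1$. Second, the specialization
$\bar v$ of $v$ at $p'$ and $s=1$ satisfies $\bar v=v^0$ if $\rho=\infty$,
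and $\ord_t(\bar v-v^0)>\rho$ otherwise.

If $\rho=\infty$, then $\Xi_0=\{\xi_*\}$, and we take $A'=A_0$ and
$v=\xi_*$.

Suppose that $\rho<\infty$, and fix $\xi_0\in\Xi_0$. Let $\alpha$ be the
largest $s$-exponent among the differences $\xi_0-\eta$, $\eta\in\Xi$, of
$t$-order at most $\rho$. Since $\xi_0$ or $\xi_0-1$ is a unit, $\alpha$
exists and is non-negative. By (\ref{compare}), all $\xi-\xi_0$ with
$\xi\in\Xi_0$ lie in $s^\alpha t^\rho R_1$. So there are $a_\xi\in A_1$
with
$$\xi-\xi_*\in s^\alpha t^\rho(a_\xi+t^{1/n}R_1)\qquad(\xi\in\Xi_0).$$
Each $a_\xi-a_{\xi'}$ is zero or a unit. The series $v^0-\bar\xi_*$ has
order at least $\rho$. Its coefficient $w^0\in F$ at $t^\rho$ differs from
all $\bar a_\xi$, by the definition of $\rho$.

If $\rho\in\Z$, let $q\in A_0[w]$ be the monic polynomial whose roots are
the distinct $a_\xi$. We take
$$A'=A_0[w,1/q],\qquad p'(w)=w^0,\qquad v=\xi_*+ws^\alpha t^\rho.$$
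If $\rho\notin\Z$, then $w^0=0$, so all $a_\xi$ are non-zero. A generator
$\zeta$ of $\mu_n$ sends $\xi\in\Xi_0$ to a root $\xi'\in\Xi_0$ with
$a_{\xi'}=\zeta^{n\rho}a_\xi\neq a_\xi$. So all $a_\xi$ are units, and we
take $A'=A_0$ and $v=\xi_*$.

In both cases $\ord_t(\bar v-v^0)>\rho$, and $v-\xi$ is a monomial with
exponents $(\alpha,\rho)$ for $\xi\in\Xi_0$. For $\eta\notin\Xi_0$, the
monomial $\xi_0-\eta$ has $t$-exponent less than $\rho$ and $s$-exponent
at most $\alpha$. Hence $v-\eta=(\xi_0-\eta)+(v-\xi_0)$ is a monomial as
well.

\emph{Conclusion.} Factor each $\Gamma(P)$ into linear factors. We see
that its value at $v$ is zero or a monomial over $A'\otimes_{A_0}A_1$.
This value lies in $R_{A'}$, and $A'\otimes_{A_0}A_1$ is integral over
$A'$, so it is zero or a monomial of $R_{A'}$. Thus $\Gamma'=(\Gamma,v)$
is a $j$-family over $A'$.

The same factorization shows that $(\Gamma_p,\ \bar v+s(v^0-\bar v))$ is a
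$j$-family over $F$. It is solvable at $s=1$, so $\Gamma'_{p'}$ is solvable
by $(*)_j$. We finish by applying the induction hypothesis to $\Gamma'$
and $p'$.
\end{proof}

\begin{corollary}\label{constant}
Let $A$ be a regular noetherian domain over $k$, and let
$\gamma:O_0\to A[[t]]$ be a homomorphism. Suppose that
$\ord_t\fd(\gamma_p)$ has the same finite value $\omega$ at all geometric
points $p$ of $\Spec A$. If one $\gamma_p$ is solvable, then all of them
are.
\end{corollary}
\begin{proof}
Given two geometric points, choose $(u,a)\in k^d\times k^\times$ such that
$\Delta(y+ru,ar)$ has order $\omega$ at both. The image of this polynomial
in $A[[t]]$ is divisible by $t^\omega$. Invert its coefficient at
$t^\omega$. Then the substitution $(y,r)\mapsto(y+ru,ar)$ turns $\gamma$
into a $0$-family. Now apply Proposition \ref{deform}, and use that
geometric points lift to any elementary extension.
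\end{proof}

\section{General results}
Let $Y\subset\A^d_k$ be a smooth irreducible closed subvariety that
strictly contains $X$. We first deal with arcs that are much closer to $X$
than to $\Sing X$.

Let $f_\tau$ be a column formed by $q$ of the generators $f_i$, with
$1\le q\le d$. Put $\fc_\tau=((f_\tau):\cI)$. Let $\fj_\tau$ be generated
by the $q\times q$ minors of $\partial f_\tau/\partial y$. Let $\fa_\tau$
be generated by those $q\times q$ minors of
$(f_\tau\mid\partial f_\tau/\partial y)$ that involve the first column.
We define
$$\fh=\cI+\sum_\tau\fc_\tau\fj_\tau,\qquad
\fa=\cI^2+\sum_\tau\fc_\tau\fa_\tau.$$
The ideal $\fh$ is the one used by Elkik \cite{Elk}. We have
$\cI^2\subset\fa\subset\cI$. At a smooth point of $X$, some $f_\tau$ is a
minimal system of generators of $\cI$. Using Cramer's rule, we see that
$\fh=(1)$ and $\fa=\cI$ outside $\Sing X$.

\begin{lemma}\label{hensel}
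If $\psi\notin\cL(X)$ and $\ord_t\fa(\psi)>4\ord_t\fh(\psi)$, then
$$d_X(\psi)=\ord_t\fa(\psi)-\ord_t\fh(\psi).$$
\end{lemma}
\begin{proof}
Put $\varepsilon=\ord_t\fh(\psi)$. Then $\ord_t\cI(\psi)>2\varepsilon$, so
$\varepsilon=\ord_t(\fc_\tau\fj_\tau)(\psi)$ for some $\tau$. After
invertible linear changes, over the power series ring, of the entries of
$f_\tau$ and of the coordinates $w$, we may assume that
$$f_i(\psi+w)=f_i(\psi)+t^{\varepsilon_i}w_i+
(\text{terms of degree}\geq2\text{ in }w),\qquad 1\le i\le q,$$
where $\sum\varepsilon_i=\ord_t\fj_\tau(\psi)$. Put
$n=\min_i(\ord_tf_i(\psi)-\varepsilon_i)$. Then $\varepsilon<n<\infty$,
and $\fc_\tau\fa_\tau$ has order $n+\varepsilon$ along $\psi$.

Substitute $w=t^nw'$ and divide the $i$-th equation by
$t^{n+\varepsilon_i}$. Hensel's lemma shows that $f_\tau(\psi+w)=0$ has a
solution with $\ord_tw=n$, and there is none with $\ord_tw>n$. Since
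$n>\varepsilon$, some element of $\fc_\tau$ is non-zero at $\psi+w$. Hence
$\psi+w$ lies on $X$, and $d_X(\psi)=n$.

For any $\tau'$, Taylor's formula gives
$f_{\tau'}(\psi)\equiv-(\partial f_{\tau'}/\partial y)(\psi)\,w$ modulo
$t^{2n}$. So $\fc_{\tau'}\fa_{\tau'}$ has order at least $n+\varepsilon$.
The ideal $\cI^2$ has order at least $2n$. Therefore
$\ord_t\fa(\psi)=n+\varepsilon$.
\end{proof}

We now define
$$\fb=\fa\cdot\fh\cdot(\fa+\fh^4)\cdot\prod_{i=0}^M(\fd_i+\fh^{4M}).$$
This ideal has zero set $X$, and it equals $\cI$ outside $\Sing X$.

Let $h:Y'\to Y$ be any log resolution of $\fb\cO_Y$, with divisor
$E=h^{-1}(X)$. Let $Z\to Y'\times\tilde X$ be any log resolution of the
product of the pull-back of $\fb\cO_{Y'}$ with the ideal
$(y_1-x_1,\dots,y_d-x_d)$. Let $E'_j$ be the components of its divisor,
and let $\delta_j$ be the multiplicity of the second ideal along $E'_j$.
We compare types by means of the morphism $Z\to Y'$.

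\begin{theorem}\label{main}
Let $\psi\in\cL(Y)\setminus\cL(X)$, and let $(S,c)$ be the type of its
lifting to $Y'$. Then $d_X(\psi)$ depends only on $(S,c)$, and
\begin{equation}\label{program}
d_X(\psi)=\max\Big\{\sum_{j\in I(S')}\delta_jc'_j\ \Big|\
(S',c')\text{ is a type on $Z$ lying over }(S,c)\Big\}.
\end{equation}
\end{theorem}
\begin{proof}
Each factor of $\fb$ becomes invertible on $Y'$, with zeros in $E$. So its
order along $\psi$ is determined by the type. Put
$\varepsilon=\ord_t\fh(\psi)$. If $\ord_t\fa(\psi)>4\varepsilon$, the
first assertion follows from Lemma \ref{hensel}.

Otherwise $d_X(\psi)\le\ord_t\cI(\psi)\le4\varepsilon$ for all arcs of this
type. Fix $n$ with $1\le n\le4\varepsilon$. We have
$$\ord_t\fd(\psi,t^n)=\min_i\big(in+\ord_t\fd_i(\psi)\big)\le Mn\le
4M\varepsilon.$$
So this minimum does not change when each $\fd_i$ is replaced by
$\fd_i+\fh^{4M}$, and it is determined by the type. Since $\fd$ is
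$G$-stable, it also depends only on $\psi$ modulo $t^n$.

Let $l$ be large, and let $\Spec A$ be an affine open subset of the smooth
irreducible variety of $l$-jets of type $(S,c)$. Represent the image in
$\A^d_k$ of the universal jet by polynomials $\Psi\in A[t]^d$. Corollary
\ref{constant} applies to $(\Psi,t^n)$, and any two such open subsets
meet. Hence $d_X(\psi)\geq n$ holds either for all arcs of the given type
or for none. This proves the first assertion.

The morphism $Z\to Y'\times\tilde X$ is an isomorphism outside
$E\times\tilde X$. So, for an arc $\varphi$ on $X$, the pair
$(\psi,\varphi)$ lifts to an arc on $Z$. Its type $(S',c')$ lies over
$(S,c)$, and $\ord_t(\psi-\varphi)=\sum\delta_jc'_j$. This gives the
inequality $\le$ in (\ref{program}). Conversely, each type $(S',c')$ over
$(S,c)$ is realized by an arc on $Z$. Its image $(\psi_1,\varphi_1)$ in
$Y\times X$ satisfies
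$$d_X(\psi)=d_X(\psi_1)\geq\ord_t(\psi_1-\varphi_1)=\sum\delta_jc'_j,$$
by the first assertion.
\end{proof}

Each $E'_j$ is mapped into $E$. So the constraints (\ref{over}) leave only
finitely many candidates in (\ref{program}).

\begin{corollary}\label{embedded}
Every $X\subset Y$ has an embedded resolution $Y''\to Y$, which is an
isomorphism outside $\Sing X$, with the following property. Let $X'$ be
the strict transform of $X$, let $E_i$ be the exceptional components, and
let $\psi'$ be the lifting of an arc $\psi\in\cL(Y)\setminus\cL(X)$, with
contact orders $c_i$. Then
$$d_X(\psi)=d_{X'}(\psi')+\lambda.$$
Here $\lambda=\sum_i(\ord_{E_i}\fa-\ord_{E_i}\fh)\,c_i$ if
$\psi'(0)\in X'$. Otherwise $\lambda$ is given by \eqref{program}, where
$Y'$ is the blow-up of $X'$.
\end{corollary}
\begin{proof}
The subscheme of $Y$ defined by $\fb$ agrees with $X$ outside $\Sing X$,
so its regular points are dense. For such a subscheme, Bravo and
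Villamayor \cite{BV} construct an embedded resolution $Y''\to Y$, which is
an isomorphism outside the singular locus, and on which $\fb$ becomes the
product of $\cI_{X'}$ with an invertible ideal supported on the exceptional
divisor. Blowing up $X'$ then gives a log resolution of $\fb$. This
settles the case $\psi'(0)\notin X'$.

Now work in the local ring of $Y''$ at a point of $X'$. Divide $\fa$, and
the product of the other factors of $\fb$, by the largest possible
exceptional monomials. We obtain ideals $\fa'$ and $\fc'$ with
$\fa'\fc'=\cI_{X'}$. The prime ideal $\cI_{X'}$ does not contain $\fc'$.
So $\fa'=\cI_{X'}$, and $\fc'=(1)$ by Nakayama's lemma. In particular,
$\fh$ and $\fa+\fh^4$ are principal. The latter does not vanish on $X'$,
so it equals $\fh^4$. Hence $\fa\subset\fh^4\cI_{X'}$, and Lemma
\ref{hensel} gives the formula.
\end{proof}

\section{The geometric Poincar\'e series}
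Let $W\to\A^{d+1}_k$ be any $G$-equivariant log resolution of the
$G$-stable ideal $r\cdot(\cI_0,r)\cdot\fd$. Such resolutions exist by
functorial principalization \cite[Chapter 3]{Kol}. Since $r^M\in\fd$, the
divisor $D=\bigcup D_i$ of the resolution is the zero set of $r$. Let
$N_i\geq1$ and $\nu_i-1$ be the multiplicities of $r$ and of the Jacobian
along $D_i$, and put
$$b_i=(d+1)N_i-\nu_i.$$
The preimage of $X_0\times\{0\}$ is a union of strata, and we denote the
set of these strata by $\mathcal S$. For a stratum $S\subset D$, the
leading coefficient of $r$ is an invertible function on $V_S$. Let
$U_S\subset V_S$ be the locus where it equals $1$. The connected group $G$
preserves all $D_i$ and all strata, and it acts on $V_S$.

Choose a proper morphism $W'\to\tilde X\times\A^1_k$, which is an
isomorphism over $r\neq0$, such that $W'$ is smooth, the zero set $D'$ of
$r$ has strict normal crossings, and $(x,r):W'\to\A^{d+1}_k$ lifts to $W$.
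For a stratum $S\subset D$, we define
$$\Lambda_S=\{c\in\Z_{>0}^{I(S)}\mid\text{some type on $W'$ lies over }(S,c)\}.$$
By (\ref{over}), this set is read off from the multiplicities $a_{ij}$ of
$W'\to W$.

\begin{theorem}\label{geom}
In $\mathcal{M}_k[[T]]$, we have
$$T\,P_{geom}(T)=\LL^{-d}\sum_{S\in\mathcal S}[U_S]\sum_{c\in\Lambda_S}\
\prod_{i\in I(S)}(\LL^{b_i}T^{N_i})^{c_i}.$$
The inner sum is a polynomial in the $\LL^{b_i}T^{N_i}$ with integer
coefficients, divided by
\begin{equation}\label{denom}
\prod_{i\in I(S)}(1-\LL^{eb_i}T^{eN_i}).
\end{equation}
\end{theorem}

We shall describe the solvable arcs on $W$ over non-closed fields too,
since this is needed in Section 8. Recall that $F$ is pseudo algebraically
closed (PAC) if every geometrically irreducible variety over $F$ has an
$F$-point.

A stratum $S'$ of $W'$ that is mapped into $S$ is called \emph{dominant}
if the morphism $G\times V_{S'}\to V_S$ given by the action is dominant.
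In this case, let $C_{S'}$ be the normalization of $V_S$ in the function
field of $G\times V_{S'}$. It is finite and surjective over $V_S$. Let
$C_{S,c}$ be the disjoint union of the $C_{S'}$, taken over the dominant
strata $S'$ for which some type $(S',c')$ lies over $(S,c)$.

\begin{lemma}\label{stein}
Let $A$ be a smooth domain over $k$, let $B$ be an elementary extension,
and let $\tilde A$ be the integral closure of $A$ in $B$. Then all fibres
of $\Spec B\to\Spec\tilde A$ are non-empty and geometrically irreducible.
\end{lemma}
\begin{proof}
Integral closure commutes with extension of the base field. So we may
descend to a finitely generated field, and then pass to $\C$. On complex
points, each step of the extension is a locally trivial fibration. The
composition is a Serre fibration, and the connected components of its
fibres form a finite covering of the base. By Riemann's existence theorem,
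$\Spec B\to\Spec A$ factors through a finite \'etale cover of $\Spec A$,
over which it is smooth and surjective with connected fibres. This cover
is $\Spec\tilde A$.
\end{proof}

\begin{proposition}\label{types}
Let $\gamma$ be an $F$-arc on $W$ of type $(S,c)$, with $S\subset D$.
\begin{enumerate}
\item[(a)] If $\gamma$ is solvable, then $\ac(\gamma)$ lifts to
$C_{S,c}(F)$. The converse holds if $F$ is PAC.
\item[(b)] If $F$ is algebraically closed, then $\gamma$ is solvable if
and only if $c\in\Lambda_S$.
\item[(c)] Suppose that $\gamma$ is solvable. Let $i\in I(S)$, and let
$c^+$ be obtained by adding $e$ to $c_i$. Then every $F$-arc of type
$(S,c^+)$ with angular component $\ac(\gamma)$ is solvable. Moreover,
$\Lambda_{D_i^o}\neq\emptyset$, where $D_i^o$ is the open stratum of $D_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
An $F$-arc on $W$ that is not contained in $D$ is solvable if and only if
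it has the form $u\cdot\gamma'$, where $u\in G(F[[t]])$ and $\gamma'$ is
the image of an $F$-arc on $W'$. The arcs $\gamma'$ and $u\cdot\gamma'$
have the same type, and $\ac(u\cdot\gamma')=u(0)\cdot\ac(\gamma')$.

Put $I=I(S)$. Choose an affine neighbourhood $W_0$ of $\gamma(0)$ with
\'etale coordinates $z$, in which the components of $D$ are given by
$z_i=0$, $i\in I$, and $S$ is their intersection. We may assume that one
polynomial $\Delta(y+ru,ar)$ generates $\fd$ on $W_0$. It is a unit times
a product of powers of the $z_i$, $i\in I$. So, if $\Gamma\in W_0(R_A)$
and all $z_i(\Gamma)$, $i\in I$, are monomials, then $\Gamma$ becomes a
$0$-family after a substitution that preserves solvability. Hence
Proposition \ref{deform} and $(*)_0$ apply to $\Gamma$. Since $z$ is
\'etale, we can define a point of $W_0(R_A)$ by giving its reduction
modulo $t$ and compatible values of $z$.

Let $\gamma_1$ be an $F$-arc with the same type and angular component as
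$\gamma$. We join the two arcs by $z(\Gamma)=sz(\gamma)+(1-s)z(\gamma_1)$.
Then $(*)_0$ shows that solvability depends only on the type and the
angular component.

Let $\Spec A$ be the part of $V_S$ over $W_0$, so that
$A=\cO(S\cap W_0)[w_i^{\pm1}\mid i\in I]$. Define $\Gamma\in W_0(A[[t]])$,
with origin the projection to $S$, by $z_i=w_it^{c_i}$ for $i\in I$, the
other coordinates being constant in $t$. Let $p:A\to F$ be the point
$\ac(\gamma)$. Then $\gamma$ is solvable if and only if $\Gamma_p$ is.

(a) Suppose that $\Gamma_p$ is solvable. Proposition \ref{deform} gives an
elementary extension $B$, an extension $B\to F$ of $p$, and, after setting
$s=1$, a solution over $B[[t]]$. So $\Gamma$ is a solvable arc over the
fraction field $K$ of $B$. This yields a type $(S',c')$ over $(S,c)$, and a
$K$-point of $G\times V_{S'}$ that lifts the point $A\subset K$ of $V_S$.
Hence $S'$ is dominant. Since $G\times V_{S'}$ is normal, it maps to
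$C_{S'}$, and we get a $K$-point of $C_{S'}$. This point is defined over
$B$, because $B$ is normal and $C_{S'}$ is finite over $V_S$. Composing
with $B\to F$, we obtain the required lifting of $p$.

Conversely, suppose that $F$ is PAC and that $p$ lifts to an $F$-point of a
component $C_{S'}$ of $C_{S,c}$. Now let $K$ be the function field of
$G\times V_{S'}$. The point $A\subset K$ is the angular component of a
solvable $K$-arc of type $(S,c)$. Apply Proposition \ref{deform} to
$\Gamma$ and this point. We get an elementary extension $B$, an
$A$-homomorphism $B\to K$, and a solution over $B[[t]]$. The homomorphism
sends $\tilde A$ into the integral closure of $A$ in $K$, which is the
coordinate ring of $C_{S'}$ over $\Spec A$. So $p$ extends to
$\tilde A\to F$. By Lemma \ref{stein} and the PAC property, it extends to
$B\to F$. Hence $\Gamma_p$ is solvable.

(b) A solvable arc has $c\in\Lambda_S$, by the first paragraph.
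Conversely, if $c\in\Lambda_S$, then some arc of type $(S,c)$ is solvable.
By (a), $C_{S,c}$ is non-empty, so it surjects onto $V_S$. Now apply (a)
again.

(c) Modify $\Gamma$ by putting $z_i=w_ist^{c_i}$ for the given index $i$.
By Proposition \ref{deform}, the family with $z_i=w_is^et^{c_i}$ is
solvable over some $B[s][[t]]$, and $p$ extends to $B$. Applying this
extension and substituting $s=t$, we obtain the first assertion. Next, let
$K$ be the fraction field of $B[[t]]$. Through the inclusion
$B[s][[t]]\subset K[[s]]$, the same family is a solvable $K$-arc in the
variable $s$. Its origin lies in $D_i^o$, which proves the second
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Fix $n$, and let $l$ be large. Consider the $l$-jets $(\psi,r)$ on
$\A^{d+1}_k$ with $\pi_n(\psi)\in\pi_n(\cL(X)_{X_0})$ and
$r\equiv t^{n+1}$ modulo $t^{n+2}$. They form the product of
$\pi_n(\cL(X)_{X_0})$ with an affine space of dimension $(d+1)(l-n)-1$.

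By Proposition \ref{types}(b), the preimage of this set in $\cL_l(W)$ is a
finite disjoint union of pieces, indexed by the pairs $(S,c)$ with
$S\in\mathcal S$, $c\in\Lambda_S$ and $\sum N_ic_i=n+1$. Each piece is a
locally trivial fibration over $U_S$ in affine spaces of dimension
$(d+1)l-\sum c_i$. The map $\cL_l(W)\to\cL_l(\A^{d+1}_k)$ sends their
union onto our set. By the change of variables lemma
\cite[Lemma 3.4]{DL99}, each piece is a union of fibres of this map, and
it is a piecewise trivial fibration over its image in affine spaces of
dimension $\sum(\nu_i-1)c_i$. Comparing classes, we find
\begin{equation}\label{coeff}
[\pi_n(\cL(X)_{X_0})]=\LL^{-d}\sum_{(S,c)}[U_S]\,\LL^{\sum b_ic_i},
\end{equation}
which proves the formula.

By Proposition \ref{types}(b) and (c), $\Lambda_S$ is stable under addition
of $e\N^{I(S)}$. So the monomials $\tau^c$, $c\in\Lambda_S$, span a
submodule of $\Q[\tau_i\mid i\in I(S)]$ over $\Q[\tau_i^e\mid i\in I(S)]$.
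This module is finitely generated. Its multigraded Hilbert series is
therefore an integer polynomial divided by $\prod(1-\tau_i^e)$.
\end{proof}

\section{Poles}
The candidate poles in Theorem \ref{geom} are governed by the ratios
$b_i/N_i$. These can be found on $W'$, which has dimension $m+1$. Let
$N'_j$ be the multiplicity of $r$ along $D'_j$. For
$L\subset\{1,\dots,d\}$, consider the logarithmic form
$$\omega_L=\Big(\bigwedge_{l\in L}dx_l\Big)\wedge\frac{dr}{r}.$$
Let $\ell_{q,j}\in\N\cup\{\infty\}$ be the least order of vanishing along
$D'_j$ of the $\omega_L$ with $|L|=q$, viewed as sections of
$\Omega^{q+1}_{W'}(\log D')$. We put
$$b'_j=\max_{0\le q\le m}(qN'_j-\ell_{q,j}).$$
The $\ell_{q,j}$ play the role that the logarithmic Jacobian ideals have
in the toric case \cite{CG1}.

\begin{theorem}\label{poles}
Let $S\subset D$ be a stratum with $\Lambda_S\neq\emptyset$.
\begin{enumerate}
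\item[(a)] For each $i\in I(S)$, there is an index $j$ with
$b_i/N_i=b'_j/N'_j$. In particular, $0\le b_i/N_i\le m$.
\item[(b)] We have $|I(S)|\le m+1$. If $m\geq1$, then no value is taken by
more than $m$ of the ratios $b_i/N_i$, $i\in I(S)$.
\end{enumerate}
Consequently, let $m\geq1$, and specialize $\mathcal{M}_k$ to a field of
characteristic zero in which $\LL$ is not a root of unity. Then all poles
of $P_{geom}$ have order at most $m$.
\end{theorem}
\begin{proof}
Let $\Phi:G\times W'\to W$ be given by the action, so that $y=x+ru$. Let
$z_i$ be local equations of the $D_i$, and use multi-index notation. The
sheaf $\Omega^{d+1}_W(\log D)$ is locally generated by
$\omega=z^{-\nu}dy_1\wedge\dots\wedge dy_d\wedge dr$. Along
$\{0\}\times W'$ we have, up to a unit,
$$\Phi^*\omega=\sum_L\pm\Big(\bigwedge_{l\notin L}du_l\Big)\wedge\eta_L,
\qquad\eta_L=z^br^{-|L|}\omega_L.$$
Hence all $\eta_L$ are regular logarithmic forms on $W'$.

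Let $S'$ be a dominant stratum, mapped into a stratum $S_1$. By generic
smoothness and equivariance, $G\times V_{S'}\to V_{S_1}$ is smooth at a
general point of $\{0\}\times V_{S'}$. The cotangent bundle of $V_{S_1}$ is
the pull-back of $\Omega^1_W(\log D)$. The same holds for $V_{S'}$, and
these identifications are compatible with $\Phi$. So some $\eta_L$ is
non-zero at the generic point of $S'$.

(a) By Proposition \ref{types}(c) and (a), there is a dominant stratum
$S'$ over $D_i^o$. Take $j\in I(S')$. Then $N'_j=a_{ij}N_i$. The least
order of the $\eta_L$ along $D'_j$ is zero, which means that
$b'_j=a_{ij}b_i$. The inequalities follow from $\ell_{0,j}=0$ and
$\ell_{q,j}\geq0$.

(b) The set $\Lambda_S$ contains a translate of $e\N^{I(S)}$. So it is not
covered by finitely many proper linear subspaces. We can therefore choose
$c\in\Lambda_S$ such that every type $(S',c')$ over $(S,c)$ has
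$|I(S')|\geq|I(S)|$. By Proposition \ref{types}, one such $S'$ is
dominant. In particular, $|I(S)|\le\dim W'=m+1$.

It remains to exclude the case where $m\geq1$, $|I(S)|=m+1$, and
$b_i=\alpha N_i$ for all $i\in I(S)$. In this case $S'$ is a point. Over
$k^{alg}$, choose formal coordinates $z'$ at this point that define the
components of $D'$ and satisfy $r=(z')^{N'}$. Up to a unit, $\eta_L$ equals
$(z')^{(\alpha-|L|)N'}\omega_L$.

If $L\neq\emptyset$, then $\bigwedge_{l\in L}dx_l$ is exact. Write it as
$d(\sum_\kappa(z')^\kappa\theta_\kappa)$, where the $\theta_\kappa$ are
logarithmic forms with constant coefficients. Then
$$\omega_L=\sum_\kappa(z')^\kappa\,d\log(z')^\kappa\wedge\theta_\kappa
\wedge d\log(z')^{N'}.$$
The terms with $\kappa$ proportional to $N'$ are zero, so $\eta_L$ vanishes
at $S'$. Thus $\Phi^*\omega$ is, at this point, a non-zero multiple of
$du_1\wedge\dots\wedge du_d\wedge dr/r$. It follows that $G$ has an orbit
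of dimension $d$ in $V_S$.

On the other hand, the stabilizer of a point of $S$ is unipotent, and it
acts on the fibre of $V_S$ through characters. So it acts trivially on
this fibre. All orbits in $V_S$ therefore have dimension at most
$\dim S=d-m<d$, which is a contradiction.

For the last assertion, note that each factor in (\ref{denom}) has simple
roots, and that factors with different ratios have no common root.
\end{proof}

The series is additive in $X_0$, and it only depends on a neighbourhood of
$X_0$. So the bound on the order of the poles holds for non-affine
varieties as well.

\section{Examples}
\emph{The bound on the order of the poles is optimal.} Let $X=X_0$ be
defined in $\A_k^{m+1}$ by $y_0(y_0-y_1\cdots y_m)=0$. Its two components
are affine spaces. They meet along the divisor $y_1\cdots y_m=0$ of
$\A^m_k$. Counting the jets on the components and on their intersection,
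we get
$$\LL^{-m}P_{geom}(\LL^{-m}T)=\frac{1}{1-T}
\Big(1+\Big(\frac{\LL-1}{\LL-T}\Big)^m\Big).$$
This series has a pole of order $m$.

\medskip
\emph{Integer programs cannot be avoided.} Let $p_1,\dots,p_l$ be positive
integers with sum $p$, and let $X$ be the hypersurface
$y_1^{p_1}\cdots y_l^{p_l}=xz^{2p}$. Let $\psi$ be the arc given by
$x=t^a$, $y=0$, $z=t^b$, where $0\le a<2b$. Comparing orders on both sides
of the equation, we see that
$$d_X(\psi)\geq2b\iff a\in\N p_1+\dots+\N p_l.$$
So $d_X$ can encode membership in an arbitrary numerical semigroup.

\medskip
\emph{An arbitrary embedded resolution does not suffice.} Let $k=\C$. For
small $\epsilon$, let $X_\epsilon$ be the surface
$z^3+\epsilon x^4z+x^6+y^6=0$. Blow up the origin with weights $(1,1,2)$,
and then resolve the only singular point of the new ambient space, which
is not on the strict transform. This single morphism is an embedded
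resolution of all $X_\epsilon$. The strict transform meets the exceptional
locus transversally along a smooth curve $C_\epsilon$ of genus $4$. The
numerical data and the topological types of the strata do not depend on
$\epsilon$.

The triple cover $(x:y):C_\epsilon\to\mathbb P^1$ has $6$ ramification
points if $\epsilon=0$, and $12$ otherwise. Away from these points, the
Jacobian ideal of the resolution of $X_\epsilon$ is the ideal of
$C_\epsilon$. At a point of ramification index $a+1$, it is $x(x,w^a)$ in
suitable local coordinates $(x,w)$. Now compute the motivic volume of the
arcs through the origin by the change of variables formula. It equals
$\LL^{-2}[C_\epsilon]/(\LL+1)$, plus one correction for each ramification
point. Each correction is $-\LL^{-3}$ plus terms of lower dimension. By
\cite[Theorem 7.1]{DL99}, this volume is the limit of $\LL^{-2(n+1)}$ times
the $n$-th coefficient of the local series. Hence the local series for
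$\epsilon=0$ and for $\epsilon\neq0$ differ, even after taking virtual
Poincar\'e polynomials.

\section{The arithmetic series}
A field of characteristic zero is pseudo-finite if it is PAC and has
absolute Galois group $\hat\Z$. Let $K_0^{mot}(Var_k)$ be the image of
$K_0(Var_k)$ in the Grothendieck ring of Chow motives. Denef and Loeser
\cite[Sections 2 and 3]{DL01} attach to each ring formula $\theta$ over
$k$ an element $\chi(\theta)\in K_0^{mot}(Var_k)\otimes\Q$. It is additive
and multiplicative, and it is invariant under definable bijections over
the pseudo-finite fields containing $k$. For a quantifier-free formula it
is the class of the corresponding constructible set. If $k$ is finitely
generated, the traces of Frobenius on $\chi(\theta)$ count the solutions
of $\theta$ over the finite residue fields of a suitable model of $k$.

Let $\varphi_n$ be a formula whose solutions over each field $F$ are the
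$n$-jets of the $F$-arcs on $X$ with origin in $X_0$. It exists by
Greenberg's theorem, and by definition
$P_{arith}(T)=\sum_n\chi(\varphi_n)T^n$. Let $\theta_{S,c}$ be the formula
that describes the points of $U_S$ which lift to a rational point of the
finite cover $C_{S,c}$. Only finitely many such formulae occur.

\begin{theorem}\label{arith}
Over $K_0^{mot}(Var_k)[\LL^{-1}]\otimes\Q$, we have
$$T\,P_{arith}(T)=\LL^{-d}\sum_{S\in\mathcal S}\sum_{c\in\Lambda_S}
\chi(\theta_{S,c})\prod_{i\in I(S)}(\LL^{b_i}T^{N_i})^{c_i}.$$
The inner sum is a polynomial divided by \eqref{denom}. In particular, the
conclusions of Theorem \ref{poles} on the poles also hold for $P_{arith}$.
\end{theorem}
\begin{proof}
The piecewise trivial fibrations in the proof of (\ref{coeff}) are defined
over $k$. By Proposition \ref{types}(a), over a pseudo-finite field the
condition $\varphi_n$ pulls back, on the piece indexed by $(S,c)$, to the
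condition $\theta_{S,c}$ on the angular component. So (\ref{coeff}) holds
with $\chi(\varphi_n)$ on the left, and with $\chi(\theta_{S,c})$ in place
of $[U_S]$.

Fix $S$, and order the finitely many equivalence classes of formulae
$\theta_{S,c}$ by implication over pseudo-finite fields. Let $\theta$ be
one of them. By Proposition \ref{types}(a) and (c), the set of
$c\in\Lambda_S$ for which $\theta$ implies $\theta_{S,c}$ is stable under
addition of $e\N^{I(S)}$. So its generating series has denominator
(\ref{denom}). By descending induction on $\theta$, the same holds for the
set of $c$ for which $\theta_{S,c}$ is equivalent to $\theta$.
\end{proof}

Following Loughran, Skorobogatov and Smeets \cite{LSS}, we call a finite
\'etale scheme over a field $K$ \emph{pseudo-split} if each element of
$\Gal(K^{alg}/K)$ fixes one of its geometric points. They use this notion
to characterize surjectivity of morphisms on $p$-adic points. Here it leads
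to a finite criterion for the equality of the two series.

\begin{theorem}\label{equal}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $P_{arith}=P_{geom}$ in $(K_0^{mot}(Var_k)\otimes\Q)[[T]]$.
\item[(ii)] For each pseudo-finite field $F\supset k$ and each $n$, every
$F$-point of $\pi_n(\cL(X)_{X_0})$ lifts to an $F$-arc on $X$.
\item[(iii)] For each $S\in\mathcal S$ and $c\in\Lambda_S$, the generic
fibre of $C_{S,c}\to V_S$ is pseudo-split.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\vartheta_n$ be the formula that describes the points of
$\pi_n(\cL(X)_{X_0})$ not satisfying $\varphi_n$. Condition (i) says that
all $\chi(\vartheta_n)$ vanish. So (ii) implies (i).

Conversely, the equality $\chi(\vartheta_n)=0$ is witnessed by an
isomorphism of Chow motives. It therefore holds over a finitely generated
subfield $k_0$ of $k$. Then $\vartheta_n$ has no solutions over the finite
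residue fields of a suitable model of $k_0$. By the transfer principle of
\cite[Section 2.4]{DL01}, it has no solutions in any pseudo-finite field
containing $k_0$. Thus (i) implies (ii).

By Proposition \ref{types}(a) and (b), condition (ii) holds if and only if
$C_{S,c}(F)\to V_S(F)$ is surjective for all pseudo-finite $F\supset k$,
all $S\in\mathcal S$ and all $c\in\Lambda_S$. Fix $S$ and $c$, and let $K$
be the function field of $V_S$.

For each $\sigma\in\Gal(K^{alg}/K)$, there is a pseudo-finite field
$F\supset K$ such that $F\cap K^{alg}$ is the fixed field of $\sigma$
\cite[Theorem 23.1.1]{FJ}. If the generic point of $V_S$ lifts to
$C_{S,c}(F)$, then $\sigma$ fixes a geometric point of the generic fibre.
So (ii) implies (iii).

Finally, assume (iii). Let $\hat V$ be the normalization of $V_S$ in a
finite Galois extension of $K$, with group $H$, that splits the generic
fibre. The components of $C_{S,c}$ are quotients $\hat V/H'$, and each
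element of $H$ is conjugate to an element of one of these subgroups $H'$.
Let $F$ be pseudo-finite, let $\phi$ be a topological generator of its
Galois group, and let $p\in V_S(F)$. Choose $\hat p\in\hat V(F^{alg})$ over
$p$. As $H$ is transitive on geometric fibres, we have
$\phi(\hat p)=\sigma\hat p$ for some $\sigma\in H$. Choose $\tau\in H$ and
$H'$ with $\tau\sigma\tau^{-1}\in H'$. The image of $\tau\hat p$ in
$\hat V/H'$ is fixed by $\phi$, so it is an $F$-point of $C_{S,c}$ over
$p$. This proves (ii).
\end{proof}

\end{document}
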